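\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{constr}[equation]{Construction}
\newtheorem{exam}[equation]{Example}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newcommand{\nc}{\newcommand}
\nc{\sA}{\mathcal A}\nc{\sD}{\mathcal D}\nc{\sG}{\mathcal G}
\nc{\sH}{\mathcal H}\nc{\sJ}{\mathcal J}\nc{\sL}{\mathcal L}
\nc{\sM}{\mathcal M}\nc{\sO}{\mathcal O}\nc{\sP}{\mathcal P}
\nc{\sQ}{\mathcal Q}\nc{\sT}{\mathcal T}\nc{\sX}{\mathcal X}
\nc{\sY}{\mathcal Y}
\nc{\ol}{\overline}\nc{\wh}{\widehat}
\nc{\cl}{\mathrm{cl}}\nc{\vir}{\mathrm{vir}}
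\renewcommand{\H}{\mathrm H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\fib}{fib}

\title{Global Kuranishi charts for derived stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasi-projective quasi-smooth derived scheme, over a field or any excellent ring, is globally the zero locus of a section of a vector bundle on a smooth scheme.
The result holds in families and equivariantly for linearly reductive groups, so it applies to the usual moduli stacks in characteristic zero.
A perfect cotangent complex of higher amplitude gives a finite tower of zero loci, and in characteristic zero a dg manifold with finitely many generators.
As an application, Gromov--Witten virtual classes in all genera are localized Euler classes on smooth projective orbifolds.
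\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parskip 0.2cm

\section*{Introduction}

Intersection theory on derived stacks is built on one local model: the derived zero locus $Z(s)$ of a section of a vector bundle $E$ on a smooth space $M$.
Such a triple $(M,E,s)$ is called a \emph{Kuranishi chart}, and its virtual fundamental class is the localized Euler class of $(E,s)$.
A quasi-smooth derived stack has charts locally.
The constructions of Behrend--Fantechi \cite{BF} and Khan \cite{Khan} produce a virtual class without gluing them.

We show that, under the usual quasi-projectivity hypothesis, a single chart suffices.

\subsection{Schemes}

\begin{thmx}\label{A}
Let $A$ be an excellent ring and $X$ a quasi-smooth derived scheme of finite type over $A$ with an ample line bundle.
There exist a smooth quasi-projective $A$-scheme $M$, sections $s_1,\dots,s_m$ of a line bundle on $M$, and an isomorphism of derived schemes
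\[ X \simeq Z(s_1,\dots,s_m). \]
\end{thmx}

The statement has content for classical schemes.
Every quasi-projective local complete intersection is a global complete intersection of divisors in a smooth variety.
Every regular quasi-projective scheme over $\mathbf Z$ is a complete intersection in a smooth one.

The space $M$ cannot be prescribed.
For example, a twisted cubic is not the zero locus of a rank two bundle on any neighbourhood in $\mathbf P^3$, since its normal bundle has degree $10$.
We prove instead that any quasi-smooth closed immersion $X\to P$, with $P$ quasi-projective and possibly singular, factors as $X=Z(s)\subseteq M\to P$ with $M\to P$ smooth (Theorem~\ref{thm:main}).
This also gives charts in families.

\subsection{Stacks and group actions}

\begin{thmx}\label{B}
Let $G$ be a linearly reductive group over a field, acting on a quasi-smooth derived scheme $Y$ of finite type with a $G$-linearized ample line bundle.
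Then $Y$ has a global $G$-equivariant Kuranishi chart.
Hence $[Y/G]$ is the zero locus of a section of a vector bundle on a smooth Artin stack.
\end{thmx}

In characteristic zero this covers the derived stacks of stable maps, and all quasi-compact open substacks of the derived stack of coherent sheaves on a smooth projective surface (Example~\ref{ex:moduli}).
No good moduli space is required.
Every morphism is induced by a map of charts, and any two of the charts we consider are dominated by a third (Proposition~\ref{prop:maps}).

\subsection{Hidden smoothness}

Kontsevich's hidden smoothness principle \cite[\S1.4]{Kon} also concerns moduli problems with higher obstructions.
For these we obtain finite presentations.

\begin{thmx}\label{C}
In Theorems~\ref{A} and \ref{B}, replace quasi-smoothness by the condition that the cotangent complex is perfect of Tor-amplitude $\leqslant n$, where $n\geqslant1$.
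Then $\sX=X$, resp.\ $\sX=[Y/G]$, fits in a tower
\[ \sX=\sX_n\to\sX_{n-1}\to\dots\to\sX_1\to\sX_0=\sM, \]
where $\sM$ is smooth and $\sX_j$ is the zero locus of a section of $E_j[1-j]$ on $\sX_{j-1}$, for vector bundles $E_j$ on $\sM$.
If the base contains $\mathbf Q$, then $\sX$ is presented by a sheaf of dg algebras on $\sM$ whose underlying graded algebra is free on a graded vector bundle of finite total rank.
\end{thmx}

\subsection{Virtual fundamental classes}

In characteristic zero the ambient space can be made proper.

\begin{thmx}\label{D}
Let $\sQ$ be a smooth proper Deligne--Mumford stack with projective coarse space over a field of characteristic zero.
Let $\sX\to\sQ$ be a quasi-smooth closed immersion.
Then $\sX$ has a global chart $(\ol\sM,\ol E,\ol s)$ with $\ol\sM$ smooth over the field and projective over $\sQ$.
In particular,
\[ \int_{[\sX]^\vir}\gamma=\int_{\ol\sM}\gamma\cdot c_{\mathrm{top}}(\ol E) \]
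for every Chow cohomology class $\gamma$ on $\sQ$.
\end{thmx}

This applies to stable maps of any genus to any smooth projective variety.
For projective schemes it says that every quasi-smooth derived structure is the derived base locus of finitely many sections of a line bundle on a smooth projective variety.

\subsection{Twisted smoothings}

Suppose that $X\subseteq P$ is projective, with normal bundle $N$.
If $X$ were a fibre of a family $M\subseteq P\times\mathbf A^m$ with smooth total space, the coordinates of $\mathbf A^m$ would give a chart.
In general there is no such family, since $N$ may have too few sections and its sections may be obstructed.

We replace $P\times\mathbf A^m$ by the total space $T$ of the negative bundle $\sO(-a)^m$.
First order extensions of $X$ into $T$ are maps $\sO(-a)^m\to N$, and we choose a surjective one.
The obstruction in order $k$ lies in a sum of copies of $\H^1(X,N(ka))$.
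For large $a$ these groups all vanish.
The resulting formal subscheme of $T$ is smooth over $P$ and meets the zero section in $X$.
Negativity also makes $T$ projective over an affine scheme, so the formal subscheme can be algebraized.

When $X$ is only quasi-projective, the obstruction groups no longer vanish.
We kill the obstruction classes by allowing poles along the boundary, of order growing linearly in $k$.

\subsection{Prior work}

The local description of quasi-smooth morphisms is in \cite{KR}.
Ciocan-Fontanine--Kapranov \cite{CFK} work with dg manifolds having finitely many generators in each degree, but possibly in infinitely many degrees.

In $C^\infty$-geometry, compact derived manifolds are global zero loci by Spivak \cite{Spi}.
Global charts for pseudo-holomorphic curves were constructed by Abouzaid--McLean--Smith \cite{AMS} and Hirschi--Swaminathan \cite{HS}.
These constructions are not algebraic, and we do not know an earlier statement of Theorems~\ref{A}--\ref{D}.

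The tools used here are classical.
Smoothing after a negative twist is close in spirit to Koll\'ar's realization of normal crossing varieties as exceptional divisors \cite{Kol12}.
The passage from formal to algebraic follows the pattern of Artin \cite{Art}.
The control of poles is a graded form of the rescaling argument in Tougeron's and Elkik's implicit function theorems \cite{Elk}.

\subsection{Limitations}

The charts are neither canonical nor modular.
In positive characteristic we do not treat groups that are not linearly reductive.
We make no claim about global critical charts for $(-1)$-shifted symplectic stacks.
The ample line bundle must exist on the derived scheme itself; it is not enough to have one on the truncation (Example~\ref{ex:sharp}).

\subsection*{Conventions}

Derived rings are simplicial commutative rings.
We grade homologically: $K$ is \emph{$m$-connective} if $\pi_iK=0$ for $i<m$, and $\H^q(\sY,K)=\pi_{-q}\mathrm R\Gamma(\sY,K)$.
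Tensor products and fibre products are derived.
Throughout, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $A$ is an excellent ring and $G$ is trivial;
\item $A$ is a field and $G$ is a linearly reductive algebraic group over $A$.
\end{enumerate}
A \emph{representation} is a finite free $A$-module with an action of $G$.

\section{Zero loci and deformations}

\subsection{Polarized quotients}

\begin{defn}
A \emph{polarized quotient} is a derived stack $\sY=[Y/G]$, where $Y$ is a derived $A$-scheme with $Y_\cl$ of finite type, together with a line bundle $L$ whose inverse image on $Y_\cl$ is ample.
A \emph{standard bundle} on $\sY$ is one of the form $U\otimes L^{-a}$, with $U$ a representation and $a\geqslant0$.
\end{defn}

We have $\H^q(\sY,K)=\H^q(Y,K)^G$ for every quasi-coherent complex $K$.
Thus $\sY$ has finite cohomological dimension, and its cohomology commutes with filtered colimits.
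For $x\in\H^0(Y,L^e)$ we write $Y_x$ for the non-vanishing locus.
We will often use the formula
\begin{equation}\label{eq:loc}
\H^q(Y_x,K)=\varinjlim_{b}\H^q(Y,K\otimes L^{eb}),
\end{equation}
where the transition maps are multiplication by $x$.

\begin{lem}\label{lem:embed}
Every polarized quotient admits a closed immersion into $[P/G]$, where $P$ is an invariant open subscheme of the projective space of a representation.
\end{lem}

\begin{proof}
Cover $Y_\cl$ by finitely many affine opens of the form $(Y_\cl)_x$.
We claim that a power of each $x$ lifts to $Y$.
The obstruction $\delta$ to lifting sections through one stage of the Postnikov tower is a derivation with values in higher cohomology of sheaves on $Y_\cl$.
Hence $\delta(x^b)=bx^{b-1}\delta(x)$ vanishes for large $b$, by \eqref{eq:loc}.
Only finitely many stages have nonzero obstruction groups, which proves the claim.

By \eqref{eq:loc} again, generators of the $A$-algebras $\pi_0\Gamma(Y_x,\sO)$ extend to sections of a common power of $L$ on $Y$.
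Choose a representation whose image contains these sections and the corresponding powers of the $x$.
It defines an equivariant map to projective space which is a closed immersion over each open $\{x\neq0\}$.
Removing the boundary of the image gives $P$.
\end{proof}

\begin{constr}\label{constr:boundary}
Let $\sP=[P/G]$ be a classical polarized quotient.
Take the closure of $P$ in a projective space as above, and blow up an invariant closed subscheme supported on the whole boundary.
After replacing $L$ by a power, this gives an open immersion
\[ j:\sP\to\ol\sP=[\ol P/G] \]
where $\ol P$ is projective over $A$, $L$ extends to a linearized ample bundle on $\ol P$, and $P$ is the complement of an invariant effective Cartier divisor $D$.

Choose $e>0$ and a representation $V$ of sections generating $L^e(-D)$.
A basis of $V$ gives sections $x_0,\dots,x_r$ of $L^e$ such that the opens $P_{x_i}$ are affine and cover $P$.
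For a standard bundle $E$ on $\sP$ and $b\geqslant1$, we obtain a surjection of standard bundles
\[ E_{(b)}:=E\otimes\Sym^bV\otimes L^{-eb}\longrightarrow E. \]
\end{constr}

\begin{lem}\label{lem:efface}
Let $\sP$ be a classical polarized quotient and $K$ a quasi-coherent complex on it.
\begin{enumerate}
\item If $K$ is connective and $\pi_0K$ is coherent, there is a map from a standard bundle to $K$ which is surjective on $\pi_0$.
\item Let $E$ be a standard bundle and $\Phi=\LSym^k(-[m])$, with $k\geqslant1$ and $m\geqslant0$.
Suppose that $K\otimes\Phi(E^\vee)$ is connective, and let $q>0$.
Then every class $o\in\H^q(\sP,K\otimes\Phi(E^\vee))$ maps to zero in $\H^q(\sP,K\otimes\Phi(E_{(b)}^\vee))$ for large $b$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{eq:loc}, generators of $\pi_0K$ on the affines $P_{x_i}$ extend to elements of $\H^0(P,K\otimes L^a)$ for some $a$.
Choose a representation whose image contains them.

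(ii) We may forget the action of $G$.
The class $o$ vanishes on each $P_{x_i}$, so it is killed by all monomials $x^\nu$ of large degree.
Write $E=U\otimes L^{-a}$.
The components of $E^\vee\to E_{(b)}^\vee$ are the monomials of degree $b$.
The functor $\Phi$ is computed by applying $\Sym^k$ termwise to a simplicial module.
Hence the induced map has the form $\sum_\nu x^\nu\otimes u_\nu$, where $x^\nu$ has degree $kb$ and
\[ u_\nu:\Phi(U^\vee)\to\Phi((U\otimes\Sym^bV)^\vee) \]
is a map of complexes of $A$-modules.
Each summand kills $o$ when $b$ is large.
\end{proof}

\subsection{Zero loci}

Let $E$ be a vector bundle on a derived stack $\sY$ and let $n\geqslant1$.
A section $s$ of $E[1-n]$ is a map $E^\vee[n-1]\to\sO_\sY$.
Its \emph{zero locus} is
\[ Z(s)=\Spec_\sY\bigl(\sO_\sY\otimes_{\LSym(E^\vee[n-1])}\sO_\sY\bigr), \]
where the two structure maps are given by $s$ and by $0$.
We have $\sL_{Z(s)/\sY}\simeq E^\vee[n]|_{Z(s)}$.
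A closed immersion is quasi-smooth if and only if it is locally of this form with $n=1$ \cite[\S2.3]{KR}.
Its cotangent complex is then $N^\vee[1]$, where $N$ is the normal bundle.

\subsection{Deformations}\label{ssec:def}

Let $i:\sX\to\sY$ be a closed immersion, and put
\[ \sT=i_*\mathrm R\mathcal Hom(\sL_{\sX/\sY},\sO_\sX). \]
Let $R$ be an augmented connective $\sO_\sY$-algebra.
A \emph{deformation} of $\sX$ over $R$ is a connective $R$-algebra $\sD$ with an isomorphism $\sD\otimes_R\sO_\sY\simeq i_*\sO_\sX$.
Let $I$ be a connective perfect complex on $\sY$, regarded as an $R$-module through the augmentation.
We recall two standard facts (see \cite[Ch.~III]{Ill} and \cite[\S7.4.2]{HA}).

\begin{enumerate}[label=(D\arabic*)]
\item Let $R'\to R$ be a square-zero extension by $I$, classified by a map $\sL_{R/\sO_\sY}\to I[1]$.
A deformation $\sD$ extends to $R'$ if and only if the composite
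\[ \sL_{\sD/R}\to\sL_{R/\sO_\sY}\otimes_R\sD[1]\to I\otimes_R\sD[2] \]
is null.
This composite is a class in $\H^2(\sY,\sT\otimes I)$.
It is natural for maps of square-zero extensions.

\item Deformations over $\sO_\sY\oplus I$ are classified by $\H^1(\sY,\sT\otimes I)$.
The class of $\sX'=\Spec\sD$ is, up to sign, the canonical map
\[ \sL_{\sX/\sY}\to\sL_{\sX/\sX'}\to i^*I[1]. \]
If $I$ is free on $v=(v_1,\dots,v_m)$ and $\sX$ has equations $f=(f_1,\dots,f_c)$, the deformation with equations $f+Jv$ has class $\pm J$.
\end{enumerate}

\section{Twisted smoothings}

This section proves the following statement.

\begin{thm}\label{thm:main}
Let $\sP$ be a classical polarized quotient and $\sX\to\sP$ a quasi-smooth closed immersion.
There exist a smooth quasi-affine morphism $\sM\to\sP$, a standard bundle $E$ on $\sP$, a section $s$ of $E|_\sM$, and an isomorphism $\sX\simeq Z(s)$ over $\sP$.
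\end{thm}

We fix $j:\sP\to\ol\sP$ and $D$ as in Construction~\ref{constr:boundary}, and write $N$ for the normal bundle of $\sX$.
Sheaves on closed substacks are identified with their direct images.

\subsection{Extension across the boundary}

\begin{lem}\label{lem:extend}
There is a closed immersion $\ol\sX\to\ol\sP$ restricting to $\sX\to\sP$ such that $\sO_{\ol\sX}$ is bounded, with coherent homotopy sheaves.
\end{lem}

\begin{proof}
We construct finitely presented algebras $\sO_{\ol\sP}=\sA_0\to\sA_1\to\cdots$ mapping to $j_*\sO_\sX$, such that $K_q=\fib(j^*\sA_q\to\sO_\sX)$ is $q$-connective.

Suppose $\sA_q$ is given.
By Lemma~\ref{lem:efface}(i) there are a vector bundle $W$ on $\ol\sP$ and a map $j^*W[q]\to K_q$ which is surjective on $\pi_q$.
We have $j_*j^*\sA_q=\varinjlim\sA_q(bD)$.
So after replacing $W$ by some $W(-bD)$, the composite $j^*W[q]\to j^*\sA_q$ extends to $W[q]\to\sA_q$.
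By adjunction, its image in $j_*\sO_\sX$ comes with a null-homotopy.
Let $\sA_{q+1}$ be the algebra of its zero locus.
The cofibre of $j^*\sA_q\to j^*\sA_{q+1}$ is $(q+1)$-connective, and its map to $K_q[1]$ is surjective on $\pi_{q+1}$.
Hence $K_{q+1}$ is $(q+1)$-connective.

Let $c$ bound the rank of $N$.
Then $\sO_\sX$ is $c$-truncated, being locally a Koszul complex, and we take $\sO_{\ol\sX}=\tau_{\leqslant c}\sA_{c+1}$.
\end{proof}

The stack $\ol\sX$ need not be quasi-smooth over $\ol\sP$ along $D$.

\subsection{The formal smoothing}

For a vector bundle $E$ on $\ol\sP$, we write $T=\Spec\Sym(E^\vee)$ for its total space.
We write $T_k=\Spec\Sym^{\leqslant k}(E^\vee)$ for the $k$th neighbourhood of the zero section $T_0=\ol\sP$.

\begin{prop}\label{prop:formal}
There exist a bundle $E=U\otimes L^{-a}(-D')$, with $D'$ a multiple of $D$ and $L^a(D')$ globally generated on $\ol P$, and closed immersions $\ol\sX_k\to T_k$ for $k\geqslant0$, such that:
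\begin{enumerate}
\item $\ol\sX_0=\ol\sX$ and $\ol\sX_{k+1}\times_{T_{k+1}}T_k\simeq\ol\sX_k$;
\item over $\sP$, the deformation $\ol\sX_1$ is classified by a surjection $E|_\sX\to N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sT$ be the complex of \S\ref{ssec:def} for $\ol\sX\to\ol\sP$.
The cotangent complex is almost perfect and $\sO_{\ol\sX}$ is bounded.
So the sheaves $\sH^q=\pi_{-q}\sT$ are coherent, and vanish for $q\ll0$.
Over $\sP$ we have $\sT=N[-1]$.
Hence $\sH^1|_\sP=\pi_0N$, and $\sH^2$ is supported on $D$.
Replacing $D$ by a multiple, we may assume that
\begin{equation}\label{eq:kill}
\sH^2\to\sH^2(D)\quad\text{is zero.}
\end{equation}

\emph{Choice of $a$.}
Choose $a_0\geqslant0$ such that $\Lambda=L^{a_0}(D)$ is globally generated on $\ol P$.
Then $\Spec_{\ol P}\Sym(\Lambda)$ is closed in the product of $\ol P$ with an affine space.
Serre vanishing on this scheme gives $b_0$ such that
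\[ \H^p(\ol P,\sH^q\otimes L^b\otimes\Lambda^l)=0
\qquad(p>0,\ q\leqslant1,\ b\geqslant b_0,\ l\geqslant0). \]
Choose $a\geqslant\max(a_0,b_0)$ such that $L^a(D)$ and $\sH^1\otimes L^a$ are globally generated.
Let $U$ be a representation of sections generating the latter, and set $F=U^\vee\otimes L^a$.
Put
\[ R_0=\sO_{\ol\sP},\qquad R_k=\Sym^k(F)\bigl((k-1)D\bigr)\quad(k\geqslant1). \]
For $k\geqslant1$, the bundle $R_k$ on $\ol P$ is a sum of copies of $L^{ka-(k-1)a_0}\otimes\Lambda^{k-1}$.
The hypercohomology spectral sequence therefore shows that
\begin{align}
\H^1(\ol\sP,\sT\otimes R_1)&\to\H^0(\ol\sP,\sH^1\otimes R_1)&&\text{is surjective,}\label{eq:surj}\\
\H^2(\ol\sP,\sT\otimes R_k)&\to\H^0(\ol\sP,\sH^2\otimes R_k)&&\text{is injective.}\label{eq:inj}
\end{align}

\emph{The deformations.}
The sum $R=\bigoplus_kR_k$ is a graded subalgebra of $\Sym(F(D))$.
We construct compatible deformations of $\ol\sX$ over its truncations $R_{\leqslant k}$.
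By \eqref{eq:surj} and (D2), the surjection $F^\vee\to\sH^1$ comes from a deformation over $R_{\leqslant1}$.

Let $k\geqslant2$, and suppose given a deformation over $R_{\leqslant k-1}$.
For $0<l<k$, the product $R_l\cdot R_{k-l}$ lies in
\[ \Sym^k(F)\bigl((k-2)D\bigr)=R_k(-D). \]
Thus $R_0\oplus\dots\oplus R_{k-1}\oplus R_k(-D)$ is a subalgebra of $R_{\leqslant k}$, and both are square-zero extensions of $R_{\leqslant k-1}$.
By naturality in (D1), the obstruction to extending over $R_{\leqslant k}$ lies in the image of
\[ \H^2(\ol\sP,\sT\otimes R_k(-D))\to\H^2(\ol\sP,\sT\otimes R_k). \]
This map is zero by \eqref{eq:kill} and \eqref{eq:inj}.
So the deformation extends.

Finally put $E=F(D)^\vee$, and define $\ol\sX_k$ by base change along $R_{\leqslant k}\to\Sym^{\leqslant k}(E^\vee)$.
This map is invertible over $\sP$, which gives (ii).
\end{proof}

We next describe these deformations over $\sP$.
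Call a smooth morphism $\Spec S\to\sP$ \emph{small} if $E$ is trivial on it and the inverse image of $\sX$ is the zero locus of functions $f=(f_1,\dots,f_c)$.
Such morphisms cover $\sP$.
The inverse image of $T$ is then $\Spec S[v]$, with $v=(v_1,\dots,v_m)$.
Put $S_k=S[v]/(v)^{k+1}$, and let $\sD_k(S)$ be the derived $S_k$-algebra corresponding to $\ol\sX_k$.

\begin{lem}\label{lem:local}
For small $S$, the limit $\sD_\infty(S)=\varprojlim\sD_k(S)$ is discrete.
It is the quotient of $S[[v]]$ by a Koszul-regular sequence
\[ \wh f=f+Jv+O(v^2), \]
where the matrix $J$ has rank $c$ at every point of $Z(f)$.
Moreover, $\sD_\infty(S)\otimes_{S[[v]]}S_k\simeq\sD_k(S)$.
\end{lem}

\begin{proof}
The equations $f$, together with their null-homotopies in $\sD_0(S)$, are $c$ points of $\fib(S\to\sD_0(S))$.
The transition map
\[ \fib(S_{k+1}\to\sD_{k+1}(S))\to\fib(S_k\to\sD_k(S)) \]
has connective fibre, namely a sum of copies of $\fib(S\to\sD_0(S))$.
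So these points lift compatibly.
We get $\wh f\in S[[v]]^c$, and compatible maps to $\sD_k(S)$ from the derived quotient of $S_k$ by $\wh f$.
These maps are invertible, as this can be checked after the nilpotent base change $S_k\to S$.
Passing to the limit, $\sD_\infty(S)$ is the derived quotient of $S[[v]]$ by $\wh f$.
The assertion about $J$ follows from (D2) and Proposition~\ref{prop:formal}(ii).

A maximal ideal of $S[[v]]$ containing $\wh f$ has the form $(\mathfrak m,v)$ with $\mathfrak m\in Z(f)$.
The image of $\wh f$ in $(S/\mathfrak m)[[v]]$ is part of a coordinate system.
Since $S\to S[[v]]$ is a flat map of noetherian rings, $\wh f$ is a regular sequence at $(\mathfrak m,v)$ \cite[Tag~00MG]{SP}.
Hence the derived quotient is discrete.
\end{proof}

\subsection{Algebraization}

Choose a representation $W$ and a surjection $W\otimes\sO_{\ol\sP}\to E^\vee$.
It exhibits $T$ as a closed substack of $[(\ol P\times\Spec\Sym W)/G]$.
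Put
\[ B=(\Sym W)^G,\qquad \wh B=\prod_kB_k,\qquad \wh T=T\times_{\Spec B}\Spec\wh B. \]
The graded $A$-algebra $B$ is finitely generated, and $\wh B$ is its completion along $B_+$.
In particular $\wh T$ is a classical noetherian stack.
Since $B_+^{k+1}$ vanishes on $T_k$, the $k$th neighbourhood of the zero section in $\wh T$ is again $T_k$.

For a coherent sheaf $\mathcal F$ on $T$, the $B$-module $\H^0(T,\mathcal F)$ is finite.
This follows from properness over $\Spec\Sym W$ and Hilbert's finiteness theorem.
If $\mathcal F$ is graded, it follows that
\begin{equation}\label{eq:complete}
\H^0(T,\mathcal F)\otimes_B\wh B=\prod_k\H^0(\ol\sP,\mathcal F_k).
\end{equation}

\begin{prop}\label{prop:alg}
There are an open substack $\Omega\subseteq\wh T|_\sP$ containing the zero section $\sP$, and a regular closed immersion $\wh\sM\to\Omega$, such that
\[ \wh\sM\times_\Omega T_1|_\sP\simeq\ol\sX_1|_\sP \]
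over $T_1|_\sP$.
\end{prop}

\begin{proof}
Let $\sJ_k\subseteq\sO_{T_k}$ be the ideal of $(\ol\sX_k)_\cl$, and put $\sJ_{-1}=0$.
The maps $\sJ_k\to\sJ_{k-1}$ are surjective.
Their kernels $\sG_k\subseteq\Sym^k(E^\vee)$ form a graded ideal $\sG$, which we regard as a coherent sheaf on $T$.

Apply Serre's theorems to the projective morphism to $\Spec\Sym W$.
For large $b$ we have $\H^1(\ol P,\sG_k\otimes L^b)=0$ for all $k$, and $\sG$ is generated by the images of finitely many maps
\[ V_l\otimes L^{-b}\to\sG_{d_l}\subseteq\sJ_{d_l}, \]
with $V_l$ representations.
The vanishing lets us lift these maps compatibly to all $\sJ_k$ with $k\geqslant d_l$.
By \eqref{eq:complete}, the lifts define maps $V_l\otimes L^{-b}\to\sO_{\wh T}$.
Let $\wh\sM\subseteq\wh T$ be the classical closed substack defined by their images.

Take a small $S$.
The inverse image of $\wh T$ is the spectrum of the noetherian ring $\widetilde S=S[v]\otimes_B\wh B$, whose $(v)$-adic completion is $S[[v]]$.
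The chosen generators of the ideal of $\wh\sM$ belong to $(\wh f)\subseteq S[[v]]$.
Their initial forms generate the ideal of initial forms of $(\wh f)$, which is $\sG$.
By completeness they generate $(\wh f)$.

The map $\widetilde S\to S[[v]]$ is faithfully flat at the points where $v=0$.
So Lemma~\ref{lem:local} shows that $\wh\sM\to\wh T$ is a regular immersion along the zero section $\sP$, and hence on an open neighbourhood $\Omega$ of it.

We also obtain maps from the coordinate ring of $\wh\sM\times_{\ol\sP}\Spec S$ to $\sD_\infty(S)$.
These are maps of \emph{discrete} rings, natural in $S$, so no further coherence is needed.
Their composites with $\sD_\infty(S)\to\sD_1(S)$ descend to a morphism
\[ \ol\sX_1|_\sP\to\wh\sM\times_{\wh T}T_1|_\sP. \]
It is invertible by flatness of $\widetilde S\to S[[v]]$ and the last assertion of Lemma~\ref{lem:local}.
It remains to restrict $\wh\sM$ to $\Omega$.
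\end{proof}

\subsection{Approximation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ring $B$ is excellent, so $B\to\wh B$ is regular.
By Popescu's theorem \cite[Tag~07GC]{SP}, $\wh B$ is a filtered colimit of smooth $B$-algebras $C$.

For some such $C$, the open $\Omega$ descends to an open $\Omega_C\subseteq T|_\sP\times_B C$, and $\wh\sM$ is the derived base change of a quasi-smooth closed immersion $\sM_C\to\Omega_C$.
To see this, fix a bound on the virtual codimension.
Over discrete rings, quasi-smooth closed immersions then form a smooth sheaf of spaces which commutes with filtered colimits, by finite presentation.
These spaces are uniformly truncated, because Koszul complexes are.
Descent along an affine atlas is therefore a finite limit, and commutes with the filtered colimit.

By smoothness, the map $C\to\wh B\to B/B_+^2$ lifts to a map of $B$-algebras $C\to B'$, where $B'$ is \'etale over $B$ and $B'/B_+^2B'=B/B_+^2$ \cite[Tag~07M7]{SP}.
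Derived base change along $C\to B'$ gives a quasi-smooth closed immersion
\[ \sM'\to\Omega',\qquad \Omega'\subseteq T|_\sP\times_BB'\ \text{open}. \]
The stack $\Omega'$ is \'etale over $T|_\sP$, and the inverse image of $T_1|_\sP$ in it maps isomorphically to $T_1|_\sP$.
The two maps $T_1|_\sP\to\Omega_C$, through $\Omega$ and through $\Omega'$, agree.
Proposition~\ref{prop:alg} now gives
\begin{equation}\label{eq:first}
\sM'\times_TT_1\simeq\ol\sX_1|_\sP,
\qquad\text{hence}\qquad
\sM'\times_TT_0\simeq\sX.
\end{equation}

The second isomorphism says that $\sX$ is the zero locus of the tautological section $s$ of $E$ on $\sM'$.
The first says that local equations for $\sM'$ in $\Omega'$ restrict to equations for $\ol\sX_1$.
Since $J$ has full rank, their differentials along the fibres of the smooth morphism $\Omega'\to\sP$ are independent at each point of $\sX$.
By the Jacobian criterion, $\sM'\to\sP$ is smooth on an open neighbourhood $\sM$ of $\sX$.
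This morphism is quasi-affine by construction.
\end{proof}

\section{Global charts}

\subsection{Existence}

\begin{proof}[Proof of Theorems~\ref{A} and \ref{B}]
Lemma~\ref{lem:embed} gives a closed immersion into a polarized quotient $\sP$ which is smooth over $A$.
The transitivity triangle shows that this immersion is quasi-smooth.
Apply Theorem~\ref{thm:main}.
When $G$ is trivial, a standard bundle is a sum of copies of one line bundle.
\end{proof}

The stack $\sM$ is again a polarized quotient, as is every zero locus in it.
Thus the quasi-smooth polarized quotients are \emph{exactly} the zero loci of sections of vector bundles on smooth polarized quotients.

\begin{exam}\label{ex:moduli}
Work in characteristic zero.
On a quasi-compact open of the derived stack of coherent sheaves on a smooth projective variety, the direct images $\mathcal V_n$ of high twists of the universal sheaf are vector bundles.
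The frame bundle of $\mathcal V_n$ has as its truncation an open subscheme of a Quot scheme, on which $\det\mathcal V_{n'}$ is ample for $n'\gg n$.
So this stack is a polarized quotient.
The same argument applies to the derived stack of stable maps \cite{STV}, using powers of a relatively ample bundle on the universal curve and the Hilbert scheme.
Theorem~\ref{B} applies to stable maps and to sheaves on surfaces.
Theorem~\ref{C} applies to sheaves in every dimension.
\end{exam}

\begin{exam}\label{ex:sharp}
Let $S$ be a complex abelian threefold whose N\'eron--Severi group is generated by an ample class $h$.
Contraction with $h$ is a surjection $\H^2(S,T_S)\to\H^3(S,\sO_S)$.
Choose $\kappa$ with nonzero image.
It defines a square-zero extension $X$ of $S$ by $\sO_S[1]$.
Locally $X$ is the zero locus of the zero function on $S$, so it is quasi-smooth.
No ample bundle on $S$ extends to $X$, because the obstruction is a nonzero multiple of $\kappa\cdot h$.

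Suppose that $X$ were closed in a smooth separated scheme $M$.
The complement of a dense affine open of $M$ meeting $S$ is a divisor.
Its restriction to $S$ is effective and nonzero, hence ample, and its line bundle extends to $X$.
This is a contradiction, although $X_\cl$ is smooth and projective.
\end{exam}

\subsection{Maps of charts}

In this subsection, charts $(\sM,E,s)$ have $\sM$ a smooth polarized quotient, and all morphisms are over $BG$.
A \emph{map of charts} $(\sM,E,s)\to(\sM',E',s')$ consists of $g:\sM\to\sM'$ and $\psi:E\to g^*E'$ with $\psi(s)=g^*s'$.
It induces a morphism $Z(s)\to Z(s')$.

\begin{prop}\label{prop:maps}
Let $\sX$ be a quasi-smooth polarized quotient.
Every morphism $\sX\to Z(s')$ is induced by a map from some chart of $\sX$ to $(\sM',E',s')$.
Any two charts of $\sX$ receive maps from a third which induce the identity of $\sX$.
\end{prop}

\begin{proof}
The second claim follows by applying the first to the diagonal of $\sX$ and the product of the two charts.

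For the first, embed $\sX$ in a smooth $\sP$, and apply Theorem~\ref{thm:main} to $\sX\to\sP\times_{BG}\sM'$.
We get a chart $(\sM,E,s)$ with $E$ standard and a map $g:\sM\to\sM'$.
The given morphism amounts to a lift $\tau\in\H^0(\sM,g^*E'\otimes I)$ of $g^*s'$, where
\[ I=\fib(\sO_\sM\to\sO_\sX)=[\,\cdots\to\Lambda^2E^\vee\to E^\vee\,]. \]
Let $I_k\subseteq I$ be the subcomplex of terms $\Lambda^lE^\vee$ with $l\leqslant k$.
It suffices to lift $\tau$ to $g^*E'\otimes I_1=\mathcal Hom(E,g^*E')$.

Suppose that $\tau$ has been lifted to $g^*E'\otimes I_k$, with $k\geqslant2$.
The obstruction to lifting it one step further lies in $\H^{k-1}(\sM,g^*E'\otimes\Lambda^kE^\vee)$.
Let $\sM_{(b)}\to\sM$ be the affine bundle of lifts of $s$ to $E_{(b)}$.
With its tautological section it is another chart of $\sX$, mapping to $(\sM,E,s)$.
By Lemma~\ref{lem:efface}(ii), applied to $\Phi(E^\vee)=\Lambda^kE^\vee[k]$, the obstruction vanishes on this chart for large $b$.
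We conclude by descending induction on $k$.
\end{proof}

\subsection{Higher amplitude}

Higher obstruction spaces can be removed by the same idea.
The parameters now have positive homological degree, so no algebraization is needed.

\begin{prop}\label{prop:higher}
Let $\sP$ be a classical polarized quotient and $\sX\to\sP$ a closed immersion with $\sL_{\sX/\sP}$ perfect of Tor-amplitude $\leqslant n$, where $n\geqslant2$.
There is a factorization $\sX\to\sX'\to\sP$ by closed immersions such that $\sL_{\sX'/\sP}$ is perfect of Tor-amplitude $\leqslant n-1$, and $\sX$ is the zero locus of a section of $E[1-n]$ on $\sX'$ for a standard bundle $E$.
\end{prop}

\begin{proof}
The complex $\sT[n]$ is connective, with coherent $\pi_0$.
By Lemma~\ref{lem:efface}(i), choose $\varphi:E\to\sT[n]$ surjective on $\pi_0$.
Put
\[ R=\LSym(E^\vee[n-1])=\bigoplus_kR_k. \]
For $k\geqslant1$, the perfect complex $R_k$ is $(n+k-2)$-connective \cite[\S25.2.4]{SAG}.
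So $\sT\otimes R_k$ is $(k-2)$-connective.

By (D2), $\varphi\in\H^1(\sP,\sT\otimes R_1)$ defines a deformation over $R_{\leqslant1}$.
Suppose it has been extended over $R_{\leqslant k-1}$, with $k\geqslant2$.
The next obstruction lies in $\H^2(\sP,\sT\otimes R_k)$.
Replace $E$ by $E_{(b)}$, and pull back the deformation along the induced map of algebras.
For large $b$ this kills the obstruction, by Lemma~\ref{lem:efface}(ii), and $\varphi$ remains surjective on $\pi_0$.
Once $k$ exceeds the cohomological dimension of $\sP$, the obstruction group itself is zero.
After finitely many replacements we therefore have compatible deformations $\sD_k$ over all $R_{\leqslant k}$.

Put $\sO_{\sX'}=\varprojlim\sD_k$.
The connectivity of $R_k$ tends to infinity, so $\sO_{\sX'}\otimes_R\sO_\sP\simeq\sO_\sX$.
Thus $\sX$ is a zero locus on $\sX'$ of the required form, and $\sX'_\cl=\sX_\cl$.

Consider the triangle
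\[ \sL_{\sX'/\sP}|_\sX\to\sL_{\sX/\sP}\to E^\vee[n]|_\sX. \]
By (D2), the second map is dual to $\pm\varphi$.
It is therefore injective on $\pi_n$ after restriction to any residue field.
Hence the first term is perfect of Tor-amplitude $\leqslant n-1$.
The same holds for the connective complex $\sL_{\sX'/\sP}$, as both properties can be checked on the classical truncation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Embed $\sX$ in a smooth $\sP$ by Lemma~\ref{lem:embed}.
Then $\sL_{\sX/\sP}$ is perfect of Tor-amplitude $\leqslant n$.
Apply Proposition~\ref{prop:higher} $n-1$ times, and then Theorem~\ref{thm:main}.
This gives the tower.

Now suppose that $A$ contains $\mathbf Q$.
Assume inductively that $\sX_{j-1}$ is presented by a dg algebra $\sA$ on $\sM$ of the stated kind.
The section defining $\sX_j$ is a map $E_j^\vee[j-1]\to\sA$ in the derived category.
By finite cohomological dimension, it factors through the subcomplex of $\sA$ in degrees $\leqslant l$ for some $l$.
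This is a bounded complex of vector bundles.

Every coherent sheaf on $\sM$ is a quotient of a vector bundle, by Lemma~\ref{lem:efface}(i).
So the map is represented by a chain map $K[j-1]\to\sA$, where $K\to E_j^\vee$ is a left resolution by vector bundles.
Such a resolution is locally split, so we may truncate it above degree $l$ and assume that it is finite.
Then $\sA\otimes\Sym(K[j])$, with the differential determined by this chain map, presents $\sX_j$.
\end{proof}

\subsection{Proper charts}

\begin{proof}[Proof of Theorem~\ref{D}]
The stack $\sQ$ has the form $[Q/\mathrm{GL}_N]$ with $Q$ quasi-affine, by \cite[\S\S4--5]{Kre} and \cite[Thm.~1.1]{Tot}.
It is thus a polarized quotient, with $L=\sO$.
Theorem~\ref{thm:main} gives a chart $(\sM,E,s)$ with $E$ defined on $\sQ$.

By Lemma~\ref{lem:embed}, $\sM$ is locally closed in a projective bundle over $\sQ$.
Resolution and principalization in characteristic zero commute with smooth morphisms \cite[Thms.~3.35, 3.36]{Kol07}, so they apply to its closure.
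We obtain a smooth stack $\sM_1$, projective over $\sQ$, in which $\sM$ is the complement of a divisor $D_1$.
For large $b$, the section $s$ extends to a section $s_1$ of $E(bD_1)$.

Since $\sX$ is proper, it is open and closed in $Z(s_1)$.
Write $Z(s_1)=\sX\sqcup\sY$, so that $\sY$ is supported on $D_1$.
Principalize the ideal of $\sY_\cl$.
This gives a projective morphism $\ol\sM\to\sM_1$, invertible away from $\sY$, such that $\ol\sM$ is smooth and this ideal becomes $\sO(-D_2)$ for a divisor $D_2$.
Then $s_1$ comes from a section $\ol s$ of $\ol E=E(bD_1-D_2)$ with no zeros over $\sY$.
Hence $Z(\ol s)\simeq\sX$.
The integration formula follows from Corollary~\ref{cor:fund} below.
\end{proof}

If $\sQ$ is a projective scheme, we can instead take $G$ trivial and $L$ ample.
Then $\ol E$ is a sum of copies of one line bundle.

\begin{exam}
Let $\sX=[Y/G]$ be a derived stack of stable maps to a smooth projective variety $Z$, in characteristic zero.
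The ample bundle on its coarse space constructed in \cite[\S4.3]{FP} is the determinant of a direct image, so it is defined on $\sX$.
Take it as $L$.
In the proof of Lemma~\ref{lem:embed} we may then choose the sections $x$ to be invariant.
The orbits in $Y$ are closed in the affine opens $\{x\neq0\}$ and have finite stabilizers, so $Y$ maps to the stable locus.

The quotient of the stable locus is a smooth separated Deligne--Mumford stack with quasi-projective coarse space.
By \cite[Thm.~5.3]{Kre}, it is locally closed in a stack $\sQ$ as in Theorem~\ref{D}.
Applying that theorem to $\sX\to\sQ\times Z^n$ gives a proper chart on which the $n$ evaluation maps extend.
\end{exam}

\subsection{Fundamental classes}

Fix a multiplicative coefficient theory as in \cite[\S2]{Khan}, and write $[\sX/\sY]$ for the bivariant fundamental class constructed there.

\begin{cor}\label{cor:fund}
Let $\sX\to\sY$ be a quasi-smooth morphism of polarized quotients over $BG$, with $\sY$ classical.
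It factors as $\sX=Z(s)\to\sM\to\sY$, where $\sM\to\sY$ is smooth and $s$ is a section of a vector bundle $E$ on $\sM$.
For any such factorization,
\[ [\sX/\sY]=s^*[\sM/E]\circ[\sM/\sY], \]
where $[\sM/E]$ is the Thom class of the zero section.
In particular, over a field, the virtual class in Chow homology is the localized top Chern class of $(E,s)$.
\end{cor}

\begin{proof}
Embed $\sX$ in a smooth $\sP$, and apply Theorem~\ref{thm:main} to $\sX\to\sP\times_{BG}\sY$.
The immersion $\sX\to\sM$ is the base change of the zero section along $s$.
The formula therefore follows from the compatibility of fundamental classes with composition and base change \cite[\S3.2]{Khan}.
\end{proof}

The proof uses only these two compatibilities.
On the morphisms of Corollary~\ref{cor:fund}, they therefore determine the fundamental class from its values on smooth morphisms and on zero sections.

\end{document}
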